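# BPS homology of links: a categorification of LMOV integrality

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every framed link and every coloring by partitions, we construct finite-dimensional graded vector spaces whose Euler characteristics are the Labastida–Mariño–Ooguri–Vafa (LMOV) invariants. We prove a refined LMOV formula, which expresses the equivariant Poincaré series of the $y$-ified Khovanov–Rozansky homology of all cables through these spaces. For positive torus knots and links in the torus framing, we prove that the refined BPS numbers are nonnegative in every color and genus.

## 1. Introduction

### 1.1. The problem and previous results

Let $L=L_1\cup\dots\cup L_r$ be an oriented link with framings $f_1,\dots,f_r$. For a tuple of partitions $\lambda=(\lambda_1,\dots,\lambda_r)$, let $W_\lambda$ be its framed colored HOMFLYPT invariant. We use the skein relation $\sigma-\sigma^{-1}=z=q^{1/2}-q^{-1/2}$, with positive curl $a^{1/2}$ and unknot $(a^{1/2}-a^{-1/2})/z$. Put $s_\lambda[X]=\prod_c s_{\lambda_c}[X_c]$ and
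$$Z_L=\sum_\lambda(-1)^{\sum_c f_c|\lambda_c|}\,W_\lambda\, s_\lambda[X].$$
Write $\operatorname{Exp}(g)=\exp\sum_{k\ge1}g^{(k)}/k$, where $g^{(k)}$ is obtained by raising every variable to the $k$-th power. Large $N$ duality [OV, LMV, MV] predicts
$$Z_L=\operatorname{Exp}\Big(z^{-2}\sum_{\lambda\ne\emptyset}n_\lambda\, s_\lambda[zX]\Big),\qquad n_\lambda\in\mathbb Z[z^2,a^{\pm1/2}].\tag{1}$$

The numerical predictions of the duality are now theorems. Zhou [Zh] identified $Z_L$ for the framed unknot with an open Gromov–Witten series, and Ekholm and Shende [ES] gave a curve-counting interpretation for all links. The integrality (1) is due to Liu and Peng [LP] in framing zero, and to Liu, Peng and Zhu [LPZ] in all framings.

The proofs of (1) are divisibility arguments, and the physics predicts more. The $n_\lambda$ should be Euler characteristics of finite-dimensional *spaces* of BPS states. These spaces should govern link homology [GSV, GIKV]. For torus knots and links, the refined BPS numbers should be nonnegative [KN]. To my knowledge, beyond the fundamental color, neither the spaces nor a refined formula has been established for general links. We prove these three predictions in Khovanov–Rozansky homology.

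### 1.2. Results

Our vector spaces are graded by monomials $q^iT^ja^l$, and we put
$$t=T^2/q,\qquad \zeta=(1-q)(1-t)/T .$$
A vector of degree $q^iT^ja^l$ has parity $j+l$ and contributes $(-1)^{j+l}q^iT^ja^l$ to $\operatorname{sdim}$. Thus $\operatorname{sdim}$ records the full Poincaré series, and setting $T=1$ takes the Euler characteristic. All tensor products obey the Koszul sign rule.

For $\mathbf n\in\mathbb N^r$, let $L^{\mathbf n}$ be the cable with $n_c$ parallel copies of $L_c$. Let $H_{\mathbf n}(L)$ be its $y$-ified triply graded homology [GH], normalized as in §3. It is a module over a polynomial ring with variables $x_j,y_j$, of degrees $q,t$, for each component $j$ of the cable.

For a graded representation $M$ of $S_{\mathbf n}=\prod_cS_{n_c}$, put
$$\operatorname{ch}M=\sum_\lambda\operatorname{sdim}\operatorname{Hom}(S^\lambda,M)\,s_\lambda[Y],$$
where $S^\lambda$ is the Specht module.

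**Theorem A.** *The group $S_{\mathbf n}$ acts on $H_{\mathbf n}(L)$, and this representation is an invariant of the framed link. The series $\mathcal Z_L=\sum_{\mathbf n}\operatorname{ch}H_{\mathbf n}(L)$ specializes to $Z_L$ under*
$$T=1,\qquad p_k(Y_c)=(-1)^{f_c}a^{k(f_c-1)/2}(q^{k/2}-q^{-k/2})\,p_k(X_c).\tag{2}$$

**Theorem B (categorified LMOV formula).** *For every framed link $L$ and every $\lambda\neq\emptyset$ there are finite-dimensional triply graded spaces $\mathrm{BPS}^k_\lambda(L)$, $0\le k<|\lambda|$, defined by the complex (3) below. They are invariants of $L$. With $\Omega_\lambda=\sum_k(-1)^k\operatorname{sdim}\mathrm{BPS}^k_\lambda(L)$,*
$$\mathcal Z_L=\operatorname{Exp}\Big(\frac{1}{(1-q)(1-t)}\sum_{\lambda\ne\emptyset}\Omega_\lambda\,s_\lambda[Y]\Big).$$
*Each $\mathrm{BPS}^k_\lambda(L)$ is an $\mathfrak{sl}_2$-module in which degree $q^iT^ja^l$ has weight $i$ and the raising operator has degree $q/t$. In particular, $\Omega_\lambda\in\mathbb Z[\zeta,T^{\pm1},a^{\pm1}]$.*

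At $T=1$ we have $\zeta=-z^2$, so Theorems A and B give a new proof of (1) in all framings. For a knot, $\mathrm{BPS}^0_{(1)}$ is the reduced triply graded homology tensored with an exterior algebra on one generator, in line with [GSV].

**Theorem C (positivity).** *Suppose that every $H_{\mathbf n}(L)$ is free over $\mathbb C[y]$. Then $\mathrm{BPS}^k_\lambda(L)=0$ for $k\ne|\lambda|-1$, and*
$$(-1)^{|\lambda|-1}\Omega_\lambda=\sum_{g\ge0}\ \sum_{j,l\in\mathbb Z}N_{\lambda,g,j,l}\;\zeta^g(-T)^j(-a)^l,\qquad N_{\lambda,g,j,l}\in\mathbb Z_{\ge0}.$$
*The hypothesis holds for every positive torus knot or link, with the framing induced by the torus.*

This is the homological form of the positivity conjecture of Kameyama and Nawata [KN]. Their conjecture concerns refined Chern–Simons invariants, and I do not prove that $\mathcal Z_L$ equals their series. For the framed unknot, §8 proves positivity directly for the Macdonald series.

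### 1.3. Method and credit

We show that the homologies of the cables form a factorizable family of coherent sheaves on the spaces $(\mathbb C^2)^n$. That factorization leads to plethystic exponentials is Okounkov's lemma [Ok, Re]. The additional observation here is that the factorization isomorphisms extend across the diagonals, which have codimension two. This produces an actual complex whose cohomology is the BPS space. Positivity then follows from the depth argument of Peskine and Szpiro [PS].

Crossing-change maps come from [GH], the Lefschetz operator from [GHM], and virtual crossings from [KR]. Symmetric group actions on undeformed homologies of cables appear in [GLW, GW, HRW], and on $y$-ified homology of powers of the full twist in [GH]. Section 5 adapts the horizontal trace methods of [BPW, GW, GHW] and the slide maps of [LMRSW].

## 2. Factorization systems

A *colored set* is a nonempty finite set $J$ with a map to $\{1,\dots,r\}$. Put $\mathcal O_J=\mathbb C[x_j,y_j:j\in J]$. Order the set partitions $\pi$ of $J$ by refinement, with the one-block partition $\hat1$ largest. Let $U_\pi\subset(\mathbb C^2)^J$ be the open set where $(x_i,y_i)\ne(x_j,y_j)$ for all $i,j$ in different blocks.

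A *factorization system* is a family of finitely generated graded $\mathcal O_J$-modules $H_J$, functorial in color-preserving bijections, with the following two properties. We write $H_\pi=\bigotimes_{P\in\pi}H_P$.

* **(F1)** There is a graded decomposition $H_J=H_J^0\otimes\mathbb C[u,v]$ in which $x_j-u$ and $y_j-v$ act on the first factor.
* **(F2)** We are given degree-zero isomorphisms of sheaves $\Psi_\pi:H_J\to H_\pi$ over $U_\pi$. They are natural in bijections and transitive under refinement, and $\Psi_{\hat1}=\mathrm{id}$.

**Lemma 2.1.** *Assume (F1). Each of the following pairs is a regular sequence on $H_\pi$:*

1. $\bar x=\sum_jx_j$ *and* $\bar y=\sum_jy_j$;
2. *for $\pi\neq\hat 1$, the products $\prod(x_i-x_j)$ and $\prod(y_i-y_j)$ over pairs in different blocks.*

*Proof.* Write $H_\pi=H^0\otimes\mathbb C[u_P,v_P:P\in\pi]$ and filter by degree in the $u_P,v_P$. In each case the leading terms are a nonzero polynomial in the $u_P$ and a nonzero polynomial in the $v_P$. These form a regular sequence on the associated graded module, which suffices. ∎

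The second pair vanishes off $U_\pi$. So $H_\pi$ has depth at least two along the complement of $U_\pi$, and $H_\pi=\Gamma(U_\pi,H_\pi)$. Hence $\Psi_\pi$ extends uniquely to a module map $H_J\to H_\pi$. Tensor products of these give transitive maps $H_{\pi'}\to H_\pi$ for $\pi\le\pi'$.

Define
$$\mathcal C_J^k=\bigoplus_{\hat1=\pi_0>\pi_1>\dots>\pi_k}H_{\pi_k},\qquad 0\le k<|J|,$$
with differential
$$(dh)(\pi_1,\dots,\pi_{k+1})=\sum_{i=1}^k(-1)^ih(\pi_1,\dots,\widehat{\pi_i},\dots,\pi_{k+1})+(-1)^{k+1}\Psi\, h(\pi_1,\dots,\pi_k).$$
For $J$ with $|\lambda_c|$ elements of color $c$, set
$$\overline{\mathcal C}_J=\mathcal C_J/(\bar x,\bar y)\mathcal C_J,\qquad \mathrm{BPS}^k_\lambda=\operatorname{Hom}_{\operatorname{Aut}J}\big(S^\lambda,H^k(\overline{\mathcal C}_J)\big).\tag{3}$$
The character of a family is the sum of its characters over isomorphism classes of $J$.

**Proposition 2.2.** *Let $H$ be a factorization system.*

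(a) *The spaces $\mathrm{BPS}^k_\lambda$ are finite-dimensional.*

(b) *We have $1+\operatorname{ch}H=\operatorname{Exp}\big(\sum_\lambda\Omega_\lambda s_\lambda[Y]/((1-q)(1-t))\big)$.*

(c) *If all $H_J$ are free over $\mathbb C[y]$, then $\mathrm{BPS}^k_\lambda=0$ for $k\ne|\lambda|-1$.*

*Proof.* (a) Localize at a point off the small diagonal. Let $\kappa\ne\hat1$ be the partition recording which of its coordinates in $\mathbb C^2$ coincide. Each map $H_\pi\to H_{\pi\wedge\kappa}$ is now an isomorphism. Filter $\mathcal C_J$ by the value $\nu=\pi_k\wedge\kappa$. The graded pieces are $K_\nu\otimes H_\nu$, where $K_\nu$ is the complex of vector spaces spanned by the chains with this value.

Fix $\nu\le\kappa$. The chains with $\pi_k\ge\nu$ span the augmented cochain complex of the poset $[\nu,\hat1)$. This is acyclic, since the poset has a least element. It is also filtered by the $K_{\nu'}$ with $\nu\le\nu'\le\kappa$. By downward induction, every $K_\nu$ is acyclic.

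So $\mathcal C_J$ is exact off the small diagonal. By Lemma 2.1, $\overline{\mathcal C}_J$ is its derived restriction to $\bar x=\bar y=0$. The cohomology of $\overline{\mathcal C}_J$ is therefore finitely generated and supported at the origin.

(b) For a family $G$, put $(EG)_J=\bigoplus_\pi G_\pi$. The usual plethysm formula gives $\operatorname{ch}EG=\operatorname{Exp}(\operatorname{ch}G)-1$. The module $(E^mH)_J$ is the sum of $H_{\pi_m}$ over weak chains $\hat1\ge\pi_1\ge\dots\ge\pi_m$. Choosing the strict steps gives
$$\operatorname{ch}E^mH=g_m:=\sum_k\binom mk\operatorname{ch}\mathcal C^k\qquad(m\ge0).$$
In each degree in $Y$, the identity $\operatorname{Exp}(g_m)-1=g_{m+1}$ is polynomial in $m$. It therefore holds at $m=-1$, where it reads
$$\operatorname{Exp}\Big(\sum_k(-1)^k\operatorname{ch}\mathcal C^k\Big)=1+\operatorname{ch}H.$$
Finally, $\operatorname{ch}\overline{\mathcal C}{}^k=(1-q)(1-t)\operatorname{ch}\mathcal C^k$ by Lemma 2.1.

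(c) Let $n=|J|$. Choose a block $P$ of $\pi$ and write $H_\pi=H'\otimes\mathbb C[u_P]$. Then $\bar x$ is $|P|u_P$ plus an operator on $H'$. So $H_\pi/\bar xH_\pi\cong H'$ as $\mathbb C[y]$-modules. This is a graded summand of a free module, hence free.

Thus $\overline{\mathcal C}_J$ is a complex of free modules over $\mathbb C[y]/(\bar y)$, a polynomial ring in $n-1$ variables. The local cohomology of its terms at the origin vanishes below degree $n-1$. Since the complex starts in degree $0$, so does its local hypercohomology. By (a), that hypercohomology is $H^*(\overline{\mathcal C}_J)$. The complex ends in degree $n-1$, which proves (c). ∎

## 3. Canonical splitting of link homology

### 3.1. Recollections

We use the internal grading $Q$, the homological grading $T$ and the Hochschild homological grading $A$, with $q=Q^2$ and $a=AQ^2$. A monomial in front of an object denotes a shift. Juxtaposition denotes tensor product, and brackets are supercommutators.

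Let $R=\mathbb C[x_1,\dots,x_d]$, and let $\Bbbk=\mathbb C[y_j:j\in J]$ for a totally ordered set $J$ of *labels*. Bimodules are graded and free of finite rank on each side. The left and right actions are written $x_k$ and $x_k'$.

Given labelings $\ell,\ell':\{1,\dots,d\}\to J$, a *curved complex* is a $T$-graded bimodule $C$ with an endomorphism $\delta$ of $C\otimes\Bbbk$, of degree $T$, satisfying
$$\delta^2=\sum_k\big(y_{\ell(k)}x_k-y_{\ell'(k)}x'_k\big).$$
Morphisms are closed maps modulo homotopy. If $\ell=\ell'$, termwise Hochschild homology gives a complex, whose homology is $HY(C)$. Setting $y=0$ before taking homology gives $HHH(C)$.

Let $B_k=R\otimes_{R^{s_k}}R$. Let $\mathsf m:B_k\to R$ be multiplication, and let $\Delta:R\to B_k$ send $1$ to $x_k-x'_{k+1}$. Put $\alpha=x_k-x_{k+1}$ and $\eta=y_{\ell(k)}-y_{\ell(k+1)}$. Define
$$F(\sigma_k)=(Q^{-1}B_k\oplus Q^{-1}TR,\ \mathsf m+\eta\Delta),\qquad F(\sigma_k^{-1})=(QT^{-1}R\oplus Q^{-1}B_k,\ \Delta+\eta\mathsf m).$$
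For a braid word $b$ with labeled strands, $F(b)$ is the corresponding tensor product. We use the following standard facts [Ro, Kh, Ho, GH].

**(R1)** The $F(b)$ satisfy the braid group relations up to degree-zero homotopy equivalence. So they are invertible, and $\operatorname{End}F(b)=R\otimes\Bbbk$.

**(R2)** We have $\delta=\delta_0+\sum_ey_{\ell(e)}\xi_e$, where $e$ runs over the passages of strands through crossings. The $\xi_e$ are $\pm\Delta$ or $\pm\mathsf m$, with opposite signs for the two passages through a crossing. They anticommute and square to zero. Also $[\delta,\xi_e]=x_e^--x_e^+$, the difference of the variables to the left and right of the passage.

**(R3)** There are termwise *rotation* isomorphisms $HH(CD)\cong HH(DC)$, natural in all bimodule maps. Rotating a product is the same as rotating its factors in turn. Rotation is compatible with external tensor products and with renaming variables. Indeed, after taking free resolutions, the two sides are the same cyclic tensor product.

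**(R4)** Regard the terms of curved complexes as objects of the derived category of bimodules. Hochschild homology in the last variables defines a partial trace $\operatorname{Tr}$, with $HH\circ\operatorname{Tr}=HH$. It commutes with multiplication by complexes on the other strands. For a crossing of the last two strands with $\eta=0$, tracing the last strand gives
$$\operatorname{Tr}F(\sigma)\simeq AQT\,R,\qquad\operatorname{Tr}F(\sigma^{-1})\simeq Q^{-1}R.$$

**(R5)** For a complex $C$ of Soergel bimodules, $\operatorname{sdim}HHH(C)|_{T=1}$ is $(a^{1/2}/Q)^d$ times the skein evaluation of the closure of its class in the Hecke algebra.

Call $b$ *closed* if $\ell=\ell'$ and the labels correspond bijectively to the components of its closure. If component $j$ has $m_j$ strands and self-writhe $e_j$, put
$$H(b)=\prod_j(AQT)^{-(m_j-1+e_j)/2}\,Q^{(m_j-1-e_j)/2}\cdot HY(F(b)).\tag{4}$$
The shift is even, and all degrees in $H(b)$ are monomials in $q,T,a$. By (R2), $H(b)$ is a finitely generated $\mathcal O_J$-module.

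It satisfies (F1). Take $u$ to be the mean of the $x_k$ and $v$ the mean of the $y_j$. The bimodules and differentials are extended from the subrings generated by differences of variables, so the Künneth formula applies.

### 3.2. Canonical isomorphisms

Let $\pi$ be a partition of $J$. Call a crossing *mixed* if its labels lie in different blocks. Define $F_\pi(b)$ by replacing each mixed crossing by the permutation bimodule $V_k=B_k/(x_k-x'_{k+1})$, with zero differential. Reordering factors identifies $F_\pi(b)$ with the external product of the $F(b|_P)$, where $b|_P$ consists of the strands labeled by $P\in\pi$.

*Localizing at $\pi$* means inverting, on morphism spaces, the differences $x_k-x_l$ for strands in different blocks. By (R2), this is compatible with tensor products and rotation.

At $y=0$, the cohomology of $F_\pi(b)$ lies in $T$-degree zero and is free of rank one as a left $R$-module. It has a preferred generator $\omega$. This is the tensor product of $x_k-x_k'$ for each factor $F(\sigma_k)$ and of $1$ for the other factors.

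A morphism of $T$-degree zero between two such complexes multiplies $\omega$ by an element of $R$, or of its localization. We call this element its *symbol*. An isomorphism is *canonical* if its symbol is $1$.

By (R1), endomorphisms of $T$-degree zero are determined by their symbols. Hence **there is at most one canonical isomorphism between two such complexes**, localized or not. Composites and tensor products of canonical isomorphisms are canonical, so every diagram of them commutes. After rescaling, the equivalences in (R1) are canonical.

Consider the closed maps
$$V_k\xrightarrow{\ \iota\ }F(\sigma_k)\xrightarrow{\ \psi\ }F(\sigma_k^{-1})\xrightarrow{\ p\ }V_k .$$
Here $\iota(1)=x_k-x_k'$, the map $p$ is the projection from $B_k$, and $\psi=\mathrm{id}_{B_k}\oplus\eta\,\mathrm{id}_R$. Their symbols are $1,\alpha,1$, so each cyclic composite of the three equals $\alpha$.

Thus $\iota$ and $p$ become canonical isomorphisms when $\alpha$ is inverted, and $\psi$ becomes $\alpha$ times a canonical isomorphism. In particular, after localizing at $\pi$ there is a canonical isomorphism $F(b)\to F_\pi(b)$.

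The map $\psi$ has degree zero. Its composites with the closed map $\eta\,\mathrm{id}_{B_k}\oplus\mathrm{id}_R$ equal $\eta$. So $\psi$ is invertible wherever *either* $\alpha$ *or* $\eta$ is invertible.

For closed $b$ and a braid $g$, canonical isomorphisms and rotation define
$$c_g:H(b)\cong H(g^{-1}\cdot gb)\cong H(gbg^{-1}).$$
By uniqueness and (R3), $c_g$ depends only on the braid $g$, and $c_{g'}c_g=c_{g'g}$.

### 3.3. The splitting isomorphism

For closed $b$, the canonical isomorphism and the Künneth formula give an isomorphism
$$\Phi_\pi:H(b)\longrightarrow\bigotimes_{P\in\pi}H(b|_P)$$
after localization at $\pi$. By uniqueness and (R3), these maps are transitive under refinement, and
$$\Phi_\pi\,c_g=\Big(\bigotimes_Pc_{g|_P}\Big)\Phi_\pi.\tag{5}$$
Put $D_\pi=\prod(x_i-x_j)^{\operatorname{lk}(i,j)}$, the product being over $i<j$ in different blocks.

**Proposition 3.1.** *The map $\Psi_\pi=D_\pi\Phi_\pi$ extends uniquely to a degree-zero isomorphism over $U_\pi$.*

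*Proof.* Order the blocks, and change mixed crossings so that earlier blocks always pass over later ones. The resulting braid is $b^\downarrow=g^{-1}(\bigsqcup_Pb|_P)g$, where $g$ has only mixed crossings. By (5), the map $\Phi_\pi$ for $b^\downarrow$ is $c_g$ followed by the Künneth isomorphism. This is a degree-zero isomorphism without localization.

Each crossing change induces a degree-zero isomorphism $\psi^{\pm1}$ over $U_\pi$. Compose these with the map for $b^\downarrow$. After localization at $\pi$, a change from positive to negative between components $i$ and $j$ is $\pm(x_i-x_j)$ times the canonical isomorphism. The net number of such changes is $\operatorname{lk}(i,j)$. So the composite extends $\pm D_\pi\Phi_\pi$. Uniqueness follows from Lemma 2.1. ∎

## 4. Cables form a factorization system

### 4.1. The braid group action

Present $L$ as the closure of a framed braid $\beta$, that is, a braid with integer twists on its strands. Replace each strand of $L_c$ by a *ribbon* of $n_c$ strands, and each twist by a full twist of that ribbon. Call the result $b$. Label the $i$-th strand in every ribbon of $L_c$ by $(c,i)$, and order the labels lexicographically. Then $H_{\mathbf n}(L)=H(b)$.

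For $\gamma=(\gamma_c)\in\prod_c\mathrm{Br}_{n_c}$, let $\tilde\gamma$ be the braid with $\gamma_c$ on every ribbon of $L_c$. It commutes with $b$, up to permuting the labels. Let $\varrho(\gamma)$ be $c_{\tilde\gamma}$ followed by the renaming of the $y_j$ that restores the labels. This is a group action on $H(b)$ which permutes the $x_j$ and the $y_j$.

### 4.2. Transport around a component

Write $F=F(b)$, with the labeling required by the context. The ribbon with right end in position $i$ has its left end in a position $i^+$. Let $M$ be a curved complex of Soergel bimodules on $n_c$ strands, and let $M^{(i)}$ denote $M$ placed in position $i$. *Slides* for $M$ are closed degree-zero maps
$$\phi_i:F\,M^{(i)}\to M^{(i^+)}F,$$
one for each position $i$ of $L_c$.

Suppose that each position carries a word in such complexes, placed to the left of $F$, and apply $HY$. A *move at $i$* rotates the first letter at position $i$ to the right of $F$ and slides it back through $F$. It then becomes the last letter at $i^+$.

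Fix a base position on each component. Moving $M$ once around $L_c$, starting from the base position, gives
$$\tau_{M,N}:HY(MN\cdot F)\to HY(NM\cdot F).$$
Let $M^\vee$ be the termwise dual, with $\mathrm{coev}:R\to MM^\vee$ and $\mathrm{ev}:M^\vee M\to R$. Put
$$\chi(M)=\mathrm{ev}\circ\tau_{M,M^\vee}\circ\mathrm{coev}.$$
This map is multilinear in the slides and has three further properties.

**(T1)** With canonical slides, $\chi(F(\gamma^{-1}))=c_{\tilde\gamma}$. Indeed, up to canonical isomorphisms, the move at $i$ is conjugation by $\gamma$ in position $i$.

**(T2)** It is unchanged by a homotopy equivalence that intertwines the slides up to homotopy. This holds because its definition takes place in the homotopy category.

**(T3)** Suppose $M=M'\oplus M''$ as graded bimodules, and all slides are block upper triangular. Since $\mathrm{coev}$ and $\mathrm{ev}$ are diagonal, only the diagonal blocks contribute to $\chi(M)$ at chain level. An odd shift of a block changes the sign of its contribution, as for any supertrace. In particular, if $h:M_1\to M_2$ commutes with slides up to homotopy, its cone acquires triangular slides, and
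$$\chi(\operatorname{Cone}h)=\chi(M_2)-\chi(M_1).$$

**Proposition 4.1.** *The action $\varrho$ factors through $S_{\mathbf n}$, on both $HY$ and $HHH$.*

*Proof.* Let $\sigma$ be a generator of $\mathrm{Br}_{n_c}$. A degree count shows that the closed degree-zero maps $F(\sigma)\to F(\sigma^{-1})$ are the multiples of $\psi$. Since $F$ is invertible, degree-zero morphisms $F\,F(\sigma)^{(i)}\to F(\sigma^{-1})^{(i^+)}F$ are therefore determined by their symbols. So $\psi$ commutes with the canonical slides up to homotopy. By (T1) and (T3), it suffices to show that $\chi(\operatorname{Cone}\psi)=0$.

Cancel the component $\mathrm{id}_{B_k}$ of $\psi$. The cone becomes
$$K=(R\otimes\mathbb C^{1|1},\ \alpha E+\eta E^*),\qquad E^2=(E^*)^2=0,\quad[E,E^*]=1.$$
The degree-zero closed endomorphisms of $K$ are scalars. So if we exhibit one invertible slide at each position, every slide there is homotopic to a multiple of it.

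Both $FK^{(i)}$ and $K^{(i^+)}F$ have underlying bimodule $F\otimes\mathbb C^{1|1}$. Consider the two strands of $F$ that meet $K$. Let $\xi$ be the sum of the $\xi_e$ along the first, minus the sum along the second. Let $\alpha$ and $\alpha'$ be the differences of their variables at the left and right ends. Then $\xi^2=0$ and $[\delta,\xi]=\alpha-\alpha'$.

Sliding $K$ through $F$ interchanges the labels of these two strands. The two differentials are thus
$$D=\delta+\alpha'E+\eta E^*,\qquad D'=\delta-\eta\xi+\alpha E+\eta E^*.$$
We have $[D,\xi E]=(\alpha-\alpha')E-\eta\xi$ and $\xi E\,[D,\xi E]=0$. Hence
$$D'=(1-\xi E)\,D\,(1+\xi E).$$
So $1-\xi E$ is an invertible slide. It is triangular, with identity blocks of opposite parities. By (T3), $\chi(K)=0$ for these slides, and hence for all slides. Now apply (T2). The same chain-level argument specializes to $y=0$. ∎

### 4.3. The sign twist

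Put $\varepsilon(w)=\prod_c\operatorname{sgn}(w_c)^{f_c}$. **The action in Theorem A is $\varepsilon\varrho$.** It makes the $H_{\mathbf n}(L)$ into a family $H_J$ indexed by colored sets.

**Proposition 4.2.** *This family, with the maps $\Psi_\pi$, is a factorization system.*

*Proof.* Property (F1) was checked in §3.1. Each $b|_P$ is the corresponding smaller cable of $\beta$, so Proposition 3.1 supplies the isomorphisms in (F2). By Lemma 2.1, identities between them can be checked after localization at $\pi$. Transitivity then follows from that of $\Phi_\pi$ and $D_\pi$.

For $w\in S_{\mathbf n}$, equation (5) gives
$$\Phi_{w\pi}\,\varrho(w)=\Big(\bigotimes_P\varrho(w|_P)\Big)\Phi_\pi,$$
where $w|_P:P\to wP$ is regarded as a permutation using the orders on $P$ and $wP$. Two copies of $L_c$ have linking number $f_c$. Counting inversions between different blocks gives
$$w(D_\pi)=\varepsilon(w)\prod_P\varepsilon(w|_P)\cdot D_{w\pi}.$$
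Together these formulas say that $\Psi$ is natural for $\varepsilon\varrho$. ∎

## 5. The Euler characteristic

**Proposition 5.1.** *The substitution (2) takes $\mathcal Z_L$ to $Z_L$.*

*Proof.* In Steps 1–3 we set $y=0$.

**Step 1: slides for Soergel bimodules.** We have
$$F(\sigma_k\sigma_{k+1})B_k\simeq B_{k+1}F(\sigma_k\sigma_{k+1}),\qquad F(\sigma_k)B_k\simeq B_kF(\sigma_k),$$
together with their mirror images; see [LMRSW]. So a bimodule $B_k$ inside a ribbon passes through $F$.

Let $M$ be an external product of Soergel bimodules, one on each ribbon. Taking products and summands shows that $FMF^{-1}$ is homotopy equivalent to a bimodule in $T$-degree zero. This bimodule is its cohomology, namely $M$ with each factor moved from $i$ to $i^+$. Hence there is a unique homotopy class of slides inducing $\omega\otimes m\mapsto m\otimes\omega$ on cohomology. By uniqueness, these slides are invertible, natural and compatible with tensor products.

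The induced slides on the complex $F(\sigma_k)$ are equivalences with symbol $1$, so they are canonical. By (T1) and (T3),
$$\chi(B_k)=1+\varrho(s_k).\tag{6}$$

**Step 2: a trace functor.** Now let $R=\mathbb C[x_j:j\in J]$, and let $\mathcal S$ be the category of Soergel bimodules for $S_{\mathbf n}$. For $M\in\mathcal S$, placed on the base positions, put $G(M)=HHH(M\cdot F)$. Transport around all components gives natural isomorphisms $\tau_{M,N}:G(MN)\to G(NM)$. They satisfy
$$\tau_{R,N}=\mathrm{id},\qquad\tau_{MM',N}=\tau_{M',NM}\,\tau_{M,M'N}.\tag{7}$$
To see this, use (R3) and Step 1. Moving a product is the same as moving its factors in turn, and available moves at different positions commute. The two sides of the second identity differ only by such interchanges.

For $N=M^\vee$ and $h:NX\to X'N$, define $\operatorname{tr}(N,h)$ as the composite
$$G(X)\xrightarrow{\mathrm{coev}}G(MNX)\xrightarrow{h}G(MX'N)\xrightarrow{\tau}G(X'NM)\xrightarrow{\mathrm{ev}}G(X').$$
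Naturality and (7) give the usual relations of the horizontal trace [BPW]:
$$\operatorname{tr}(N',h')\operatorname{tr}(N,h)=\operatorname{tr}\big(N'N,(h'N)\circ(N'h)\big),\tag{8}$$
$$\operatorname{tr}\big(N,h\circ(gX)\big)=\operatorname{tr}\big(N',(X'g)\circ h\big)\qquad(g:N\to N',\ h:N'X\to X'N).\tag{9}$$
Together with the zigzag identity for duals, they also give $\tau_{N,R}\operatorname{tr}(N,\mathrm{id}_{NN})=\mathrm{id}_{G(N)}$. So $\operatorname{tr}(N,\mathrm{id}_{NN})$ is invertible.

By (8) and (9), the operator $[N]=\operatorname{tr}(N,\mathrm{id}_N)$ on $G(R)$ is additive and multiplicative in $N$, and insensitive to $Q$-shifts. The split Grothendieck ring of $\mathcal S$ at $Q=1$ is $\mathbb Z[S_{\mathbf n}]$ [So]. Since $B_k$ is self-dual up to shift, (6) shows that the resulting representation is $\varrho$. So for a Young subgroup $I\subset S_{\mathbf n}$ and $B=R\otimes_{R^I}R$,
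$$[B]=\sum_{w\in I}\varrho(w).$$

**Step 3: invariants of Young subgroups.** Choose a homogeneous basis $b_k$ of $R$ over $R^I$. In $BB=R\otimes_{R^I}R\otimes_{R^I}R$, let $\iota_k:B\to BB$ insert $b_k$ in the middle, and let $p_k:BB\to B$ be the dual projections. Put
$$u_k=\operatorname{tr}(B,\iota_k):G(R)\to G(B),\qquad v_k=\operatorname{tr}(B,p_k):G(B)\to G(R).$$
We have $(p_jB)(B\iota_k)=\iota_kp_j$. We also have
$$\sum_k(\iota_kB)(Bp_k)=\sum_k(B\iota_k)(p_kB),$$
since both sides interchange the two middle factors of $BBB$. So (8) and (9) give
$$v_ju_k=\delta_{jk}[B],\qquad\sum_ku_kv_k=|I|\operatorname{tr}(B,\mathrm{id}_{BB}).$$
The last operator is invertible. Hence $(v_k)$ is injective, $(u_k)$ is surjective, and
$$G(B)\cong\bigoplus_kQ^{\deg b_k}\,G(R)^{\varrho(I)}.$$

In the Hecke algebra, the class of $B$ divided by $\sum_kQ^{\deg b_k}$ is the symmetrizer for $I$. Its annular closure is the product of complete symmetric functions associated with $I$ [AM, Lu]. That product is also the Frobenius character of $\operatorname{Ind}_I^{S_{\mathbf n}}\mathbb C$, and such products span the symmetric functions.

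By (R5), the Euler characteristic of $\operatorname{Hom}_\varrho(S^\lambda,G(R))$ is therefore $W_\lambda$ times a monomial. After the shift (4), each copy of $L_c$ contributes
$$(a^{1/2}/Q)^{m_c}\cdot a^{(e_c-f_c)/2}\cdot a^{-(m_c-1+e_c)/2}Q^{m_c-1}=a^{(1-f_c)/2}Q^{-1}$$
to this monomial. The middle factor converts the framing $f_c$ of that copy to its blackboard framing $e_c$.

**Step 4: restoring $y$.** The $(y)$-adic filtration is finite in each degree. It gives an equivariant spectral sequence from $E_1=G(R)\otimes\Bbbk$ to $HY(F)$. The characters of these two modules differ by $(1-T^{-1})$ times the character of the submodule of eventual boundaries in $E_1$.

That submodule is finitely generated. So its character is a rational function whose denominator is a product of factors $1-q^k$ and $1-t^k$. The difference therefore vanishes at $T=1$.

Tensoring with $\Bbbk$ replaces $Y$ by $Y/(1-t)$, and $Q(1-t)=z$ at $T=1$. So the character for $\varrho$ specializes to
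$$\sum_\lambda W_\lambda\prod_cs_{\lambda_c}\big[a^{(1-f_c)/2}Y_c/z\big].$$
Twisting by the sign character replaces $s_\mu[X]$ by $(-1)^{|\mu|}s_\mu[-X]$. Twisting by $\varepsilon$ thus gives the proposition. ∎

## 6. Topological invariance

**Proposition 6.1.** *Up to isomorphism, the factorization system depends only on the framed link.*

*Proof.* By Markov's theorem, it suffices to treat conjugation of framed braids and the replacement of a twist on the last strand by a stabilization of the same sign.

The cable $g$ of a conjugating framed braid intertwines the braids $\tilde\gamma$. So $c_g$ is equivariant, and it respects $\Psi$ by (5).

For stabilization we treat the positive sign. The negative case uses the inverse words and the other formula in (R4). Let the last ribbon have $n$ strands, and put
$$X_k=(\sigma_k\cdots\sigma_{k+n-1})\cdots(\sigma_1\cdots\sigma_n).$$
The cable of the stabilized braid is $(b\sqcup1_n)X_n$, with $X_n$ on the last two ribbons. Let $K$ be the partial trace of $F(X_n)$ over its last $n$ strands.

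Closing the last strand of $X_k$ and applying (R4) leaves the braid
$$(\sigma_k\cdots\sigma_{k+n-2})X_{k-1}=X_{k-1}(\sigma_1\cdots\sigma_{n-1}).$$
By induction there is a degree-zero equivalence
$$\mu_n:K\to K':=(AQT)^nF\big((\sigma_1\cdots\sigma_{n-1})^n\big).$$
The braid here is the full twist, and (4) absorbs the shift. By (R1), the morphisms $K\to K'$ of $A$- and $T$-degree zero form the free module $R\mu_n$. It remains to choose the scalars in the $\mu_n$ compatibly with $\varrho$ and $\Psi$.

For $\gamma\in\mathrm{Br}_n$, conjugation in the traced variables and a canonical isomorphism give
$$F(\gamma)KF(\gamma)^{-1}\cong\operatorname{Tr}F\big((\gamma\sqcup\gamma)X_n(\gamma\sqcup\gamma)^{-1}\big)\cong K.\tag{10}$$
Rotation in all variables is rotation in the traced variables followed by rotation in the others. So on $HY(F(b)K)$, the action $\varrho$ is conjugation by $\tilde\gamma$, using the canonical isomorphism on $F(b)$ and (10) on $K$.

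The maps (10), the canonical maps for $K'$, and renaming of labels define a semilinear action of $\mathrm{Br}_n$ on $\operatorname{Hom}(K,K')$. An invariant equivalence induces an equivariant map on homology.

Invert all the $x_i-x_j$. The canonical splittings identify $K$ and $K'$ with the $n$-th external powers of their one-strand versions. The braid group acts on these by permuting factors. So $\mu_1^{\boxtimes n}$ defines an invariant equivalence $\mu_n^\circ$. It has degree zero, because the splittings of $K$ and $K'$ each replace $n(n-1)$ positive crossings.

Write $\mu_n^\circ=h\mu_n$, where $h$ is a degree-zero unit of the localized ring. The braid group preserves the line $\mathbb C\mu_n$, so $h$ is $S_n$-semi-invariant. A semi-invariant unit is a scalar times a power of the Vandermonde determinant. Since $h$ has degree zero, it is a scalar.

Rescale so that $\mu_n=\mu_n^\circ$. Then $\mu_n$ is invariant. It also corresponds to $\boxtimes_P\mu_{|P|}$ under the canonical splitting for each $\pi$: this is true after full localization, and the morphism modules are torsion-free. The induced isomorphisms therefore commute with $\varrho$ and $\Phi_\pi$, and hence with $\Psi_\pi$. ∎

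## 7. The $\mathfrak{sl}_2$-action

We recall the Lefschetz operator of [GHM] and check that it commutes with our maps.

For a path $p$ along the diagram, put
$$\xi_p=\sum_{e\in p}\xi_e,\qquad u_p=\sum_{e<e'}\xi_e\xi_{e'},$$
where passages are ordered along $p$. Let $x_p^-$ and $x_p^+$ be the variables at its beginning and end. By (R2),
$$[\delta,u_p]=(x_p^-+x_p^+)\xi_p-\sum_{e\in p}(x_e^-+x_e^+)\xi_e.$$
When we sum over paths covering the diagram, the last terms cancel. Indeed, the two passages through a crossing contribute $\pm2(x_k-x_k')\xi_e=0$.

For closed $b$, regard each component $j$ as a path starting at a base point. Then
$$\mathcal F=\sum_j\big(2x_j^-\,\partial_{y_j}+u_j\big)$$
commutes with $\delta$ and acts on $H(b)$ with degree $q/t$. Moving a base point past $e$ changes it by $\pm2[\delta,\xi_e\partial_{y_j}]$. So its action on homology is independent of base points. It therefore commutes with rotation, renaming of labels and the Künneth isomorphism.

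This is the operator $F_2$ of [GHM]. Their hard Lefschetz theorem [GHM, Theorem 1.11 and its corollary] says that it is the raising operator of a locally finite $\mathfrak{sl}_2$-action whose weight is the $q$-exponent, up to an overall shift. In the normalization (4) that shift is zero. Indeed, by §5, $\operatorname{sdim}H(b)|_{T=1}$ is a nonzero function of $z^2$ and $a$, and so is invariant under $q\mapsto q^{-1}$.

**Lemma 7.1.** *The operator $\mathcal F$ commutes with $\varrho$ and $\Psi_\pi$.*

*Proof.* By the constructions of these maps, it suffices to treat a map $h:F(b)\to F(b')$ which is either an equivalence from (R1) or a single crossing change $\psi$. Such a map is defined with a separate variable $y_k$ for each strand $k$. Write $\partial_k=\partial_{y_k}$, $h_k=\partial_kh$ and $d_k=x_k^--x_k^+$.

The operator
$$\mathcal F'=\sum_k\big((x_k^-+x_k^+)\partial_k+u_k\big)$$
commutes with $\delta$. So $[\mathcal F',h]$ is a closed $y$-linear map of $T$-degree $-2$. It is null-homotopic. In the first case this follows from (R1). In the second it follows from invertibility, because there is no nonzero closed map $F(\sigma)\to F(\sigma^{-1})$ of $T$-degree $-2$.

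Put the base points at the left ends of strands. After closing,
$$\mathcal F-\mathcal F'=\sum(d_k\partial_l-d_l\partial_k+\xi_k\xi_l),$$
summed over pairs of strands with $k$ before $l$ on the same component. Differentiating $[\delta,h]=0$ gives $[\xi_k,h]=-[\delta,h_k]$. Hence
$$[d_k\partial_l-d_l\partial_k+\xi_k\xi_l,\ h]=[\delta,\ \xi_kh_l-h_k\xi_l].$$
All these homotopies are $y$-linear, so they survive identifying the $y_k$ along components. Thus $[\mathcal F,h]$ is null-homotopic. ∎

A weight-preserving map of locally finite $\mathfrak{sl}_2$-modules that commutes with the raising operator is $\mathfrak{sl}_2$-linear. So $\mathcal C_J$ is a complex of $S_{\mathbf n}\times\mathfrak{sl}_2$-modules.

Since $[\mathcal F,\bar x]=0$ and $[\mathcal F,\bar y]=2\bar x$, the same criterion applies to the multiplication map $\langle\bar x,\bar y\rangle\otimes\mathcal C_J\to\mathcal C_J$. Its cokernel $\overline{\mathcal C}_J$ is therefore also a complex of $S_{\mathbf n}\times\mathfrak{sl}_2$-modules.

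## 8. Proofs of the main theorems

**Proof of Theorem A.** Combine Propositions 4.1, 5.1 and 6.1. ∎

**Proof of Theorem B.** Apply Proposition 2.2 to the system of Proposition 4.2. Invariance is Proposition 6.1, and the $\mathfrak{sl}_2$-action comes from §7.

A graded irreducible $\mathfrak{sl}_2$-module has superdimension $(-T)^j(-a)^lh_m(q,t)$, where $h_m=q^m+q^{m-1}t+\dots+t^m$. Since $q+t=1+T^2-T\zeta$,
$$\sum_{m\ge0}h_m(q,t)s^m=\frac1{(1-s)(1-T^2s)+T\zeta s}=\sum_{g\ge0}\frac{(-T\zeta s)^g}{\big((1-s)(1-T^2s)\big)^{g+1}}.\tag{11}$$
Thus $\Omega_\lambda\in\mathbb Z[\zeta,T^{\pm1},a^{\pm1}]$. ∎

**Proof of Theorem C.** The vanishing is Proposition 2.2(c). By (11), each $h_m$ is a polynomial in $\zeta$ and $-T$ with nonnegative coefficients. This gives the positivity.

In the torus framing, every cable of a positive torus link is again a positive torus link. Hogancamp and Mellit [HM] proved that the triply graded homology of such a link lies in a single parity of $T$-degree. The $(y)$-adic spectral sequence then degenerates, so the $y$-ified homology is free over $\mathbb C[y]$, as in [GH]. ∎

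### The refined Mariño–Vafa series

We end with the Macdonald deformation of the framed unknot series of [MV, Zh]. Let $\widetilde H_\mu$ be the modified Macdonald polynomials. For a box $s$ in row $i$ and column $j$, put $\chi_s=q^{j-1}t^{i-1}$.

**Corollary D.** *For every $f\ge1$,*
$$\sum_\mu\widetilde H_\mu[Y]\prod_{s\in\mu}\frac{(-a\chi_s)^{f-1}(1-a\chi_s)}{(1-q^{1+\mathrm{arm}(s)}t^{-\mathrm{leg}(s)})(1-q^{-\mathrm{arm}(s)}t^{1+\mathrm{leg}(s)})}=\operatorname{Exp}\Big(\sum_{\lambda\ne\emptyset}\frac{(-1)^{|\lambda|-1}P_\lambda\,s_\lambda[Y]}{(1-q)(1-t)}\Big),$$
*where each $P_\lambda$ is a polynomial in $-a$ whose coefficients are Schur-positive polynomials in $(q,t)$.*

*Proof.* Let $\mathcal X_n$ be the isospectral Hilbert scheme, and let $\mathcal T$ be its tautological bundle, placed in degree $a$. Consider the modules
$$\Gamma\big(\mathcal X_n,\ \Lambda^\bullet\mathcal T\otimes(\Lambda^n\mathcal T)^{\otimes(f-1)}\big).$$
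Equivariance under translations gives (F1). Over $U_\pi$, the scheme is the product of the $\mathcal X_{|P|}$ and $\mathcal T$ is the direct sum of their tautological bundles. This gives (F2).

The bundle above is a summand of a sum of tensor powers of $\mathcal T$. By Haiman's vanishing and polygraph theorems [Ha1, Ha2], it has no higher cohomology, and its sections are free over $\mathbb C[y]$. The fixed-point formula of [Ha2] identifies the total character with the left side. Everything is $GL_2$-equivariant, so Proposition 2.2 gives the claim. ∎
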